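\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Derived equivalence classes of symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\param}{\mathfrak{p}}
\newcommand{\Par}{\mathfrak{P}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Weyl}{\mathbb{A}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\Refl}{\mathcal{S}}
\newcommand{\NW}{\mathcal{W}}
\newcommand{\OCat}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Pro}{\mathcal{P}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\Hom}{\operatorname{Hom}}
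\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\md}{\operatorname{-mod}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\begin{document}
\begin{abstract}
Losev proved that Rational Cherednik algebras, and more generally symplectic reflection algebras, are derived equivalent when their parameters have integral difference. We find the necessary and sufficient condition, for all finite symplectic groups and all parameters. Two such algebras are derived equivalent if and only if the groups can be identified by a symplectic linear map so that the parameters become conjugate under the extended affine Namikawa--Weyl group. We also classify these algebras and their spherical subalgebras up to isomorphism, and the simple ones up to Morita equivalence. The proof recovers the parameter from the codimension $2$ singularities of the center in positive characteristic.
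\end{abstract}
\maketitle

\section{Introduction}
\subsection{Symplectic reflection algebras}
Let $(V,\omega)$ be a complex symplectic vector space of dimension $2n$ and $\Gamma\subset\operatorname{Sp}(V)$ a finite subgroup. Let $\Refl$ be the set of $s\in\Gamma$ with $\rk(s-1)=2$, and $\param$ the space of conjugation invariant functions $\Refl\to\C$. For $s\in\Refl$, let $\omega_s$ be the skew form with kernel $V^s$ that agrees with $\omega$ on $\operatorname{im}(s-1)$. The symplectic reflection algebra $H_c$, $c\in\param$, of Etingof and Ginzburg \cite{EG} is the quotient of $T(V)\#\Gamma$ by the relations
$$[x,y]=\omega(x,y)+\sum_{s\in\Refl}c(s)\omega_s(x,y)s,\qquad x,y\in V.$$
It is filtered, with $\deg V=1$ and $\gr H_c=S(V)\#\Gamma$. The averaging idempotent $e\in\C\Gamma$ gives the spherical subalgebra $eH_ce$. If $\Gamma$ is a complex reflection group $W$ acting on $V=\h\oplus\h^*$, then $H_{-2k}$ is the Rational Cherednik algebra with parameter $k$, normalized as in \cite{L1}.

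Rouquier conjectured \cite[Conjecture 5.6]{Ro}, and Losev proved \cite[Theorem 1.1]{L1}, that the categories $\OCat$ for two Cherednik parameters with integral difference are derived equivalent. Losev later obtained derived equivalences between the categories of all finitely generated modules, for arbitrary $\Gamma$ \cite[Theorem 1.2]{L2}; wreath products had been treated in \cite{GL}. These theorems give sufficient conditions. Our goal is to find the exact one.

Throughout, $H'_{c'}$ is the algebra attached to a second triple $(V',\Gamma',c')$. All equivalences and isomorphisms are linear over the base field. We call an isomorphism $\sigma:\Gamma\to\Gamma'$ {\it admissible} if it is induced by a symplectic linear isomorphism $V\to V'$. In this case $H'_{c'}\cong H_{c'\circ\sigma}$.

\subsection{Parameters}
For a finite group $G$, let $K_0(G)$ be its representation ring, with unit $1$ and with the bilinear form $\langle\cdot,\cdot\rangle$ for which the irreducibles are orthonormal.

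By a {\it Kleinian subgroup} of $\Gamma$ we mean the pointwise stabilizer $G$ of $V^s$, where $s\in\Refl$. It acts faithfully on the symplectic plane $V_G:=\operatorname{im}(s-1)$. The McKay correspondence attaches to $G$ a simply laced root system, with Weyl group $W_G$ and weight lattice
$$P_G:=\{\beta\in K_0(G)\mid \dim\beta=0\}.$$
Let $G_1,\ldots,G_r$ represent the conjugacy classes of Kleinian subgroups. The normalizer $N_i$ of $G_i$ acts on the corresponding Dynkin diagram. Define $\lambda_i(c)\in P_{G_i}\otimes\C$ by
\begin{equation}\label{eq:lambda}
\langle 1+\lambda_i(c),\tau\rangle=\frac{1}{|G_i|}\tr_\tau\Big(1+\sum_{s\in G_i\setminus\{1\}}c(s)s\Big),\qquad \tau\in\operatorname{Irr}(G_i).
\end{equation}
Then $\lambda=(\lambda_1,\ldots,\lambda_r)$ is an affine isomorphism from $\param$ to $\Par:=\bigoplus_i(P_{G_i}\otimes\C)^{N_i}$. The space $\Par$ carries an action of the {\it Namikawa--Weyl group} $\NW:=\prod_i W_{G_i}^{N_i}$ and contains the lattice
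$$\Lambda:=\{(\beta|_{G_1},\ldots,\beta|_{G_r})\mid \beta\in K_0(\Gamma),\ \dim\beta=0\}.$$

\subsection{Derived equivalences}
Our main result is the following.

\begin{Thm}\label{Thm:main}
The triangulated categories $D^b(H_c\md)$ and $D^b(H'_{c'}\md)$ are equivalent if and only if there is an admissible isomorphism $\sigma:\Gamma\to\Gamma'$ such that
$$\lambda(c'\circ\sigma)\in\NW\lambda(c)+\Lambda.$$
\end{Thm}

Sufficiency is a short deduction from Losev's results. The new part is necessity. For Rational Cherednik algebras the theorem says that the derived category remembers exactly the parameters of the Hecke algebra.

\begin{Cor}\label{Cor:Chered}
Let $W$ be an irreducible complex reflection group and $c,c'\in\param$. The following are equivalent.
\begin{enumerate}
\item The algebras $H_c$ and $H_{c'}$ are derived equivalent.
\item There is an admissible automorphism $\sigma$ of $W$ such that, for every reflection hyperplane, the Hecke parameters of $c$ and of $c'\circ\sigma$ agree up to a permutation and a common factor.
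\end{enumerate}
Under these conditions we also have $D^b(\OCat_c)\cong D^b(\OCat_{c'})$.
\end{Cor}

For a symmetric group, with $c=-2k$ and $c'=-2k'$, condition (2) reads $k'\in\pm k+\Z$. The last assertion of the corollary has no converse, because $\OCat_c$ is semisimple for very general $c$.

The lattice $\Lambda$ can be strictly smaller than $\bigoplus_iP_{G_i}^{N_i}$. In \cite[Section 7.1]{L1}, derived equivalences were conjectured for all shifts in the latter lattice. We show in Section \ref{SS_example} that this form of the conjecture fails for a subgroup of order $32$ in $\operatorname{Sp}_4(\C)$.

\subsection{Isomorphisms and Morita equivalences}
The same method gives three further classifications.

\begin{Thm}\label{Thm:iso}
The following hold.
\begin{enumerate}
\item $H_c\cong H'_{c'}$ if and only if $c'\circ\sigma=\chi c$ for an admissible $\sigma$ and a character $\chi:\Gamma\to\C^\times$.
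\item $eH_ce\cong e'H'_{c'}e'$ if and only if $\lambda(c'\circ\sigma)\in\NW\lambda(c)$ for an admissible $\sigma$.
\item If $H_c$ is simple, then it is Morita equivalent to $H'_{c'}$ if and only if the condition of Theorem \ref{Thm:main} holds.
\end{enumerate}
\end{Thm}

The isomorphisms here are not required to respect filtrations.

For Coxeter groups, the classification problem goes back to \cite[Conjecture 8.12]{BEG1}. Berest, Etingof and Ginzburg \cite{BEG2} solved the isomorphism and Morita problems for symmetric groups and transcendental $c$, extending the $K$-theoretic method of Hodges \cite{Ho}. They asked about all regular $c$; Theorem \ref{Thm:iso} covers these. For Kleinian singularities of types A and D, the spherical isomorphism problem was solved in \cite{BJ,Le}.

The closest earlier work is due to Tikaradze \cite{Ti}. He solved the Morita problem for direct products of finite subgroups of $\operatorname{SL}_2(\C)$, and for symmetric groups at certain rational parameters.

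\subsection{Ideas of the proof and the content}
We take two ideas from \cite{Ti}. One is to reduce modulo $p$ so that the parameter lands in $\F_p$, while the induced map on $K_0$ stays independent of $p$. The other is to lift an isomorphism between the centers to the cover with group $\Gamma$.

The argument in \cite{Ti} then needs a Morita equivalence with $H_0$ modulo $p$, which limits its range. We work instead at the generic points of the codimension $2$ strata of the center. There every $H_c$ has the same Morita type, and a derived equivalence acts on $K_0$ through an extended affine Weyl group. The parameter is recorded by the position of the global projective modules in this local $K_0$. We compute that position by degenerating to $\gr H_c$ and adapting the trace argument from Gabber's integrability theorem \cite{Ga}.

Section \ref{S_prelim} collects known results and proves sufficiency in Theorem \ref{Thm:main}. Section \ref{S_modp} deals with reduction modulo $p$, and Section \ref{S_local} contains the local computation. We prove the main results in Section \ref{S_proofs} and state an open problem in Section \ref{S_open}.

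\section{Preliminaries}\label{S_prelim}
\subsection{McKay lattices}
Let $G$ be a Kleinian subgroup and $\delta\in K_0(G)$ the class of the regular representation, so that $\dim\beta=\langle\beta,\delta\rangle$. The form
$$(\alpha,\beta):=\langle\alpha,(2-V_G)\beta\rangle$$
makes $K_0(G)$ an affine root lattice, with the irreducibles as simple roots. It is positive semidefinite with radical $\Z\delta$. The quotient $Q_G:=K_0(G)/\Z\delta$ is the finite root lattice, and $\langle\cdot,\cdot\rangle$ identifies its dual with $P_G$. Multiplication by $2-V_G$ embeds $Q_G$ into $P_G$, and the determinant gives an isomorphism $P_G/Q_G\cong\Hom(G,\C^\times)$.

\begin{Lem}\label{Lem:lattice}
Let $g$ be an endomorphism of the abelian group $K_0(G)$ preserving $(\cdot,\cdot)$. Its transpose $g^\top$ with respect to $\langle\cdot,\cdot\rangle$ restricts to an automorphism of $P_G$. If this automorphism preserves $\det$, then it lies in $W_G$.
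\end{Lem}
\begin{proof}
The map $g$ preserves $\Z\delta$, the set of null vectors. It induces an isometric embedding $Q_G\to Q_G$, which is onto by comparison of discriminants. An isometry of $Q_G$ permutes the roots, so it is an element of $W_G$ times a diagram automorphism. Finally, $W_G$ acts trivially on $P_G/Q_G$, and in each simply laced type the diagram automorphisms act on it faithfully.
\end{proof}

\begin{Lem}\label{Lem:fold}
Let a group $N$ act on the Dynkin diagram of $G$. If $\mu_1,\mu_2\in(P_G\otimes\C)^N$ are $W_G$-conjugate, then they are $W_G^N$-conjugate.
\end{Lem}
\begin{proof}
Order $\C=\mathbb{R}^2$ lexicographically. The common orbit contains a unique dominant element $\mu$, which is therefore $N$-fixed. For $a=1,2$, the set $\{w\mid w\mu=\mu_a\}$ is an $N$-stable coset of a standard parabolic subgroup. Its unique shortest element is $N$-fixed.
\end{proof}

\subsection{Quantizations of terminalizations}
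Let $X$ be a $\Q$-factorial terminalization of $V/\Gamma$. Transversally to the codimension $2$ leaf attached to $G_i$, it is the minimal resolution of $V_{G_i}/G_i$. Restriction to these resolutions identifies $H^2(X^{reg},\C)$ with $\Par$. The algebra $eH_ce$ is the algebra of global sections of the quantization of $X$ with period $\lambda(c)$; see \cite[Section 3.7]{L3} and \cite[Sections 2.2, 2.3]{L2}. Other conventions change the sign of $\lambda$ or dualize the representations, which affects neither $\NW$ nor $\Lambda$.

Let $H_\param$ be the universal algebra over $\C[\param]$, filtered with $\deg\param^*=2$. We use four known facts.
\begin{itemize}
\item[(Q1)] If $\lambda(c')\in\NW\lambda(c)$, there is a filtered isomorphism $eH_ce\cong eH_{c'}e$ inducing the identity on $S(V)^\Gamma$. See \cite[Section 2.3]{L2}.
\item[(Q2)] If $\lambda(c')-\lambda(c)$ lies in the image of $\Pic(X^{reg})$, then $H_c$ and $H_{c'}$ are derived equivalent. This is \cite[Theorem 1.2]{L2}.
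\item[(Q3)] For $c$ in a nonempty Zariski open subset of $\param$ we have $H_ceH_c=H_c$. This follows from the simplicity of $H_c$ for very general $c$, \cite[Theorem 4.2.1]{L4}, and the generic freeness of $H_\param/H_\param eH_\param$ over $\C[\param]$.
\item[(Q4)] There is a basis of $\param$ such that each basis vector $\xi$ comes with a filtered $eH_\param e$-bimodule $B_\param$ with the following properties. The module $\gr B_\param$ is finitely generated on either side and free over $\C[\param]$. Its fiber at $0$ is, up to a shift of grading, a nonzero ideal of $S(V)^\Gamma$ with its usual bimodule structure. The specialization $B_c$ of $B_\param$ at any $c$ is an $eH_{c+\xi}e$-$eH_ce$-bimodule.
\end{itemize}
The bimodules in (Q4) are the translation bimodules of \cite[Section 6.3]{BPW} and \cite[Section 3.2]{L2}. They are the global sections of quantizations of ample line bundles on $X$ without higher cohomology. The classes of such bundles span $\Par$.

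\subsection{Sufficiency}\label{SS_suff}
We first check that $\Lambda$ lies in the image of $\Pic(X^{reg})$. Let $X^{sr}\subset X^{reg}$ be the preimage of the union of the leaves of codimension at most $2$. Its complement in $X$ has codimension at least $2$, \cite[Section 2.2]{L2}.

For a representation $\tau$ of $\Gamma$, pull $(\OCat_V\otimes\tau)^\Gamma$ back to $X^{sr}$ and divide by torsion. By \cite{GSV} we get a vector bundle whose degree on the exceptional curve labeled by a nontrivial $\rho\in\operatorname{Irr}(G_i)$ is $\langle\tau|_{G_i},\rho\rangle$. Its determinant extends to $X^{reg}$ and has class $(\tau|_{G_i}-\dim\tau)_i$. These classes generate $\Lambda$. So (Q2) applies to all shifts in $\Lambda$.

It remains to treat $w\in\NW$. The lattice $\Lambda$ has finite index in the $\NW$-stable lattice $\bigoplus_iP_{G_i}^{N_i}$, so it contains a Zariski dense $\NW$-stable sublattice. Choose $\mu$ in this sublattice so that both $\lambda(c)+\mu$ and $w\lambda(c)+w\mu$ satisfy (Q3). By (Q1), the corresponding algebras are Morita equivalent. Applying (Q2) twice, we obtain a derived equivalence between the algebras with parameters $\lambda(c)$ and $w\lambda(c)$. This proves the ``if'' part of Theorem \ref{Thm:main}.

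\section{Reduction modulo $p$}\label{S_modp}
\subsection{Rings of definition}
Choose a finitely generated subring $\R\subset\C$ containing $(2|\Gamma|)^{-1}$ and a primitive root of unity of order $|\Gamma|$. We require that $(V,\omega)$, the action of $\Gamma$, and the irreducible representations of all subgroups of $\Gamma$ be defined over $\R$. When a second triple is present, we impose the same conditions for it. We will enlarge $\R$ finitely many times.

A {\it reduction} is a ring homomorphism $\R\to\F_p$. Given one, we extend scalars to $\F:=\overline{\F}_p$ and keep the same notation for the resulting objects. Note that $p$ is odd and $p\equiv1\pmod{|\Gamma|}$. The reduction identifies the representation rings over $\C$ and over $\F$ of each subgroup of $\Gamma$.

\begin{Lem}\label{Lem:dense}
Suppose we are given finitely many vectors with entries in $\R$, and every reduction kills at least one of them. Then one of the vectors is zero.
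\end{Lem}
\begin{proof}
Otherwise, invert a nonzero entry of each vector. The resulting ring maps to a number field, with image in a finite localization of the ring of integers. A sufficiently large completely split prime gives a reduction that kills none of the vectors.
\end{proof}

We also spread out the bimodules of (Q4). Their Rees bimodules are finitely generated over Noetherian graded algebras. So, by generic freeness, we may enlarge $\R$ to achieve the following. The vectors $\xi$ form a basis of the $\R$-valued parameters. The bimodules $B_\param$ are defined over $\R$, with $\gr B_\param$ free over $\R[\param]$. The fiber of $\gr B_\param$ at $0$ is a nonzero $\R$-free ideal of $S(V_\R)^\Gamma$ with $\R$-free quotient.

Consequently, for every reduction and {\it every} $c\in\param(\F)$, we have a filtered $eH_{c+\xi}e$-$eH_ce$-bimodule $B_c$ such that $\gr B_c$ is a nonzero ideal of $S(V)^\Gamma$.

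\subsection{The center}
Fix a reduction. Let $\tZ\subset S(V)$ be the subalgebra of $p$th powers and $Z:=\tZ^\Gamma$. The extension $Z\subset\tZ$ is \'etale in codimension $1$. The Weyl algebra $\Weyl=\Weyl(V)$ is Azumaya of degree $p^n$ over its center, which is $\Gamma$-equivariantly identified with $\tZ$ by $x^p\mapsto x^p$, $x\in V$.

\begin{Prop}\label{Prop:center}
Let $c\in\param(\F_p)$ and $H:=H_c$.
\begin{enumerate}
\item There is a filtered isomorphism from $Z$ onto the center of $H$ whose associated graded is the inclusion $Z\subset S(V)\#\Gamma$. Multiplication by $e$ identifies this center with that of $eHe$.
\item $eHe\otimes_Z\Frac Z\cong\Weyl^\Gamma\otimes_Z\Frac Z$ as $\Frac Z$-algebras.
\item $H$ has finite global dimension and is a maximal Cohen--Macaulay $Z$-module. For each prime $\q\subset Z$ of height at most $1$, the algebra $H_\q$ is Azumaya over $Z_\q$, and $H_\q eH_\q=H_\q$.
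\end{enumerate}
\end{Prop}
\begin{proof}
{\it Step 1}. Put $U:=eHe$ and $C:=\gr U=S(V)^\Gamma$. The degree and the principal symbol extend multiplicatively to the skew field $\Frac U$, with symbols in $\Frac C$.

Let $J\subset\Frac U$ be a nonzero finitely generated right $U$-submodule, and let $a\neq0$ satisfy $Ja\subset J$. We claim that $a\in U$. The symbols of the elements of $J$ span a fractional ideal of $C$ that is stable under the symbol of $a$. Since $C$ is normal, that symbol lies in $C$, and in particular $\deg a\geqslant0$. Subtract from $a$ an element of $U$ with the same symbol and use induction on the degree.

{\it Step 2}. Put $U_1:=eH_{c+\xi}e$. The bimodule $B_c$ is finitely generated and torsion free of rank $1$ over both $U_1$ and $U$. Fix a nonzero $b\in B_c$. The rule $ab=b\kappa(a)$ defines an isomorphism $\kappa:\Frac U_1\to\Frac U$. It preserves degrees and symbols, because the two actions of $C$ on $\gr B_c$ agree.

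If $z\in U_1$ is central, then so is $\kappa(z)$, and $zm=m\kappa(z)$ for all $m\in B_c$. By Step 1, $\kappa(z)\in U$. By symmetry, $\kappa$ identifies the centers of $U_1$ and $U$.

{\it Step 3}. For $c=0$ we have $U=\Weyl^\Gamma$. By Galois descent, its center is $Z$ and it is Azumaya in codimension $1$. Every element of $\param(\F_p)$ is a sum of the basis vectors $\xi$, with repetitions. So Step 2 proves (2), and gives a filtered isomorphism of $Z$ with the center of $U$ that is the identity on symbols. In particular, $U$ is finite over $Z$.

By Step 1, $U$ is a maximal $Z$-order, and so are its localizations. Any two maximal orders over a discrete valuation ring in a given central simple algebra are conjugate \cite{AG}. Comparing with $\Weyl^\Gamma$, we see that $U$ is Azumaya in codimension $1$.

{\it Step 4}. We pass from $U$ to $H$ as in \cite[Theorems 1.5, 3.1]{EG} and \cite[Section 3]{BC}. The map $H\to\End_{U^{opp}}(He)$ is a filtered isomorphism, because $S(V)\#\Gamma\to\End_C(S(V))$ is an isomorphism. Hence right multiplication by a central element of $U$ is given by a central element of $H$ with the same symbol. This proves (1).

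The first two properties in (3) are inherited from $\gr H$. The module $\gr(H/HeH)$ is supported on the locus with nontrivial stabilizers, which has codimension at least $2$. So $H_\q eH_\q=H_\q$ if $\q$ has height at most $1$. Then $H_\q$ is Morita equivalent to $U_\q$, and hence is Azumaya.
\end{proof}

\subsection{Isomorphisms of centers}
A formal version of the next lemma appears in \cite{Ti}.

\begin{Lem}\label{Lem:lift}
Any isomorphism $Z\to Z'$ extends to an isomorphism $\tZ\to\tZ'$ that is equivariant for an admissible $\sigma:\Gamma\to\Gamma'$.
\end{Lem}
\begin{proof}
View $L:=\Frac\tZ$ and $L':=\Frac\tZ'$ as Galois extensions of $\Frac Z$ in one separable closure. The extension $LL'/L$ is Galois of degree prime to $p$, and is unramified at the height $1$ primes of $\tZ$. By purity of the branch locus it defines an \'etale cover of the affine space $\Spec\tZ$. This space has no nontrivial connected Galois covers of degree prime to $p$, see \cite[Expos\'es X, XIII]{SGA}. Thus $L'\subset L$, and by symmetry $L=L'$. Taking integral closures gives $\tZ\cong\tZ'$, and taking Galois groups gives $\sigma$.

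The origin of $\Spec\tZ$ corresponds to a $\Gamma'$-fixed point of $\Spec\tZ'$. The cotangent spaces at these points are the Frobenius twists of $V$ and $V'$, and both representations are defined over $\F_p$. Hence $\sigma^*V'\cong V$ over $\F$, and therefore over $\C$.

It remains to make this isomorphism symplectic. Any invariant symplectic form on the complex representation $V$ equals $\omega(a\,\cdot,\cdot)$ for an invertible, equivariant and self-adjoint $a$. A square root of $a$ that is a polynomial in $a$ transforms one form into the other. So $\sigma$ is admissible.
\end{proof}

\subsection{Reduction of derived equivalences}\label{SS_spread}
Suppose that the complex algebras $H:=H_c$ and $H':=H'_{c'}$ are derived equivalent. By \cite{Ri}, there is a complex $T$ of $H'$-$H$-bimodules with an inverse $T^\vee$ under the derived tensor product, and both are perfect on either side. By Quillen's theorem on filtered rings, $\tau\mapsto H\otimes_\Gamma\tau$ identifies $K_0(\Gamma)$ with $K_0(H)$. So $T$ induces an isomorphism $\Psi:K_0(\Gamma)\to K_0(\Gamma')$.

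\begin{Lem}\label{Lem:spread}
After enlarging $\R$, the following holds for every reduction. The algebras $H_\F$ and $H'_\F$ are related by an invertible complex of bimodules $T_\F$, and for every representation $\tau$ of $\Gamma$ we have $[T_\F\otimes_\Gamma\tau]=[H'_\F\otimes_{\Gamma'}\Psi(\tau)]$ in $K_0(H'_\F)$.
\end{Lem}
\begin{proof}
The tensor products of $H,H'$ and their opposites are Noetherian of finite global dimension. So we can represent $T$, $T^\vee$ and the regular bimodules by bounded complexes of finitely generated projective bimodules. The isomorphisms $H'\to T\otimes_HT^\vee$ and $H\to T^\vee\otimes_{H'}T$ are then represented by chain maps. All these data are defined over some $\R$, which we may take to be regular and to contain the values of $c,c'$.

Let $M$ be a cohomology bimodule of $T_\R$. Choose finitely many bimodule generators $m_a$ that also generate $M\otimes_\R\Frac\R$ as a left module. After inverting an element of $\R$, the products of the $m_a$ with the finitely many generators of $H_\R$ lie in $\sum_aH'_\R m_a$. Then $M$ is finitely generated on the left. We treat the right side and $T^\vee_\R$ in the same way.

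It follows that the cones of the two chain maps have cohomology that is finitely generated on the left. This cohomology is $\R$-torsion, so it vanishes after inverting one more element. The cones are now bounded acyclic complexes of flat $\R$-modules, and they stay acyclic after any base change.

Finally, $K_0$ commutes with filtered colimits. So the finitely many equalities defining $\Psi$ hold over a suitable $\R$, and hence over $\F$.
\end{proof}

\section{The algebra in codimension $2$}\label{S_local}
\subsection{Local structure}
In this section we fix a reduction, a parameter $c\in\param(\F_p)$ and a Kleinian subgroup $G$. We write $H$ for $H_c$, and $\lambda\in P_G\otimes\F_p$ for the element defined by (\ref{eq:lambda}). Choose a basis $u,v$ of $V_G$ with $\omega(u,v)=1$, and set
\begin{gather*}
\LL:=\Frac S(V^G),\qquad \K:=\LL^p,\qquad d:=[\LL:\K]=p^{2n-2},\\
\hS:=\LL[[u,v]],\qquad \tA:=\K[[u^p,v^p]],\qquad A:=\tA^G.
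\end{gather*}
Thus $\tA$ is the completion of $\tZ$ at the generic point of the fixed locus of $G$. The ring $A$ is a complete local normal Gorenstein domain of dimension $2$. Let $\m$ be its maximal ideal.

The inertia group of that generic point is $G$. Hence $A$ is the completion of an \'etale $Z$-algebra at a prime, and
\begin{equation}\label{eq:split}
S(V)\otimes_ZA=\prod_{\Gamma/G}\hS,
\end{equation}
with $\Gamma$ permuting the factors. Let $H_A:=H\otimes_ZA$. Finally, let $\DD:=\Frac\Weyl(V^G)$, a division algebra of dimension $d$ over its center $\K$.

\begin{Lem}\label{Lem:Morita}
The $A$-algebra $H_A$ is Morita equivalent to $\DD\otimes_\K(\tA\#G)$. In particular, every finitely generated $H_A$-module that is reflexive over $A$ is projective.
\end{Lem}
\begin{proof}
Consider the difference of the classes of $H_A$ and $\DD$ in the Brauer group of $\Frac A$. By Proposition \ref{Prop:center}(2), it has $p$-power order, and over $\Frac\tA$ it becomes the class of $\Weyl(V_G)$. The latter algebra already splits over $\F[[u^p,v^p]]$. So the difference is also killed by $|G|$, and therefore vanishes.

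Thus $\mathcal{E}:=H_A\otimes_\K\DD^{opp}$ is an order in a matrix algebra over $\Frac A$. It is reflexive and Azumaya in codimension $1$. Choose a reflexive $\mathcal{E}$-stable lattice $E$ in the simple module. The inclusion $\mathcal{E}\subset\End_A(E)$ is an equality in codimension $1$, hence an equality.

Let $\q:=\m\cap Z$. Since $\K$ is finite and separable over the residue field of $\q$, every simple $H_A$-module is a summand of the base change of a simple $H_\q$-module. So $H_A$, and with it $\mathcal{E}$, has finite global dimension.

Now let $E_1$ be any reflexive $A$-module, and put $M:=\Hom_A(E,E_1)$. Since $\mathcal{E}\cong\Hom_A(\mathcal{E},A)$ as a bimodule, we have $\Ext^a_{\mathcal{E}}(M,\mathcal{E})=\Ext^a_A(M,A)=0$ for $a>0$. So $M$ is projective over $\mathcal{E}$, and $E_1$ is a summand of a sum of copies of $E$.

On the other hand, every reflexive $A$-module is a summand of a sum of copies of $\tA$, and $\End_A(\tA)=\tA\#G$; see \cite{Au}. Hence $\mathcal{E}$ is Morita equivalent to $\tA\#G$. Tensoring with $\DD$ gives the first claim. The second follows because reflexive $\tA$-modules are free.
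\end{proof}

Fix a Morita equivalence as in the lemma. For a representation $\tau$ of $G$, let $\Pro_\tau$ be the projective $H_A$-module corresponding to $\DD\otimes\tA\otimes\tau$, and let $L_\tau$ be its head. This identifies with $K_0(G)$ both $K_0(H_A)$ and the Grothendieck group of modules of finite length. We extend the notation $\Pro_\beta,L_\alpha$ linearly. Put
$$\eu(M,M'):=\sum_a(-1)^a\operatorname{length}_A\Ext^a_{H_A}(M,M').$$
The Koszul resolution gives
\begin{equation}\label{eq:Euler}
\eu(\Pro_\beta,L_\alpha)=d\langle\beta,\alpha\rangle,\qquad \eu(L_\alpha,L_{\alpha'})=d\,(\alpha,\alpha').
\end{equation}

The class group of $A$ is $\Hom(G,\F^\times)$, and the module $(\tA\otimes\tau)^G$ has divisor class $c_1$ equal to $\det\tau$. Write $H_Ae=\Pro_\pi$. Since $eH_Ae$ has rank $p^{2n}=d(\dim\pi)^2$ over $A$, we get $\dim\pi=p$. As an $A$-module, $e\Pro_\tau=\Hom(\Pro_\pi,\Pro_\tau)$ is the sum of $d$ copies of $(\tA\otimes\pi^*\otimes\tau)^G$. Using $p\equiv1\pmod{|G|}$, we obtain
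\begin{equation}\label{eq:rank}
\rk_A(e\Pro_\beta)=pd\dim\beta,\qquad c_1(e\Pro_\beta)=\det\beta\ \text{ if }\beta\in P_G.
\end{equation}

\subsection{Local derived equivalences}
Let $H'_A$ be the algebra constructed in the same way from a second triple. Here we assume that $\dim V'=\dim V$, and that the second pair $(\tA',G')$ is identified with $(\tA,G)$.

Suppose we have a tilting complex over $H'_A$ whose opposite endomorphism algebra is isomorphic to $H_A$ over $A$. Its dg endomorphism algebra is defined over $A$. So it gives an equivalence $\Phi:D^b(H_A\md)\to D^b(H'_A\md)$ that is $A$-linear and commutes with localization \cite{Ke}. Let $f$ be the induced automorphism of $K_0(G)$, where we use the classes of projectives.

\begin{Lem}\label{Lem:local_equiv}
One of the maps $\pm f$ preserves $\dim$ and restricts to an element of $W_G$ on $P_G$.
\end{Lem}
\begin{proof}
Let $\q\subset A$ be a prime of height at most $1$. The algebra $H'_{A,\q}$ is Azumaya over a field or a discrete valuation ring. Over such an algebra every complex is the sum of its shifted cohomology modules, nonzero torsion modules have self-extensions, and any two nonzero projectives admit a nonzero map between them. So the tilting complex $\Phi(H_A)_\q$ is a shifted projective module. The shift is seen at the generic point, so it does not depend on $\q$. We may assume it is zero.

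The projectives $\Phi(H_Ae)_\q$ and $(H'_Ae')_\q$ have endomorphism algebras of the same rank $p^{2n}$. So they have the same rank, and are isomorphic. Hence, for any complex $M$, the cohomology modules of $eM$ and of $e'\Phi(M)$ are isomorphic over each $A_\q$. By (\ref{eq:rank}), $f$ preserves $\dim$.

Any $\beta\in P_G$ is the class of a torsion module $M$, namely the cokernel of an injection between two projectives of equal rank. The complexes $eM$ and $e'\Phi(M)$ then have the same divisor. By (\ref{eq:rank}), $\det f(\beta)=\det\beta$.

Finally, $\Phi$ preserves the complexes with cohomology of finite length, as well as the pairing $\eu$. By (\ref{eq:Euler}), it acts on their classes by an isometry $g$ with $g^\top=f^{-1}$. Now apply Lemma \ref{Lem:lattice}.
\end{proof}

\subsection{Recovering the parameter}
The next proposition is the key step of the paper.

\begin{Prop}\label{Prop:key}
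There is an endomorphism $j$ of the abelian group $K_0(G)$ with the following properties.
\begin{itemize}
\item[(a)] $j(\tau|_G)=[H_A\otimes_\Gamma\tau]$ for every representation $\tau$ of $\Gamma$.
\item[(b)] $\dim j(\beta)=p\dim\beta$ for all $\beta$, and $j|_{P_G}\in W_G$.
\item[(c)] $j(1+\lambda)=0$ in $K_0(G)\otimes\F_p$.
\end{itemize}
\end{Prop}

By (b), $j$ is invertible over $\Q$, and it is injective on $P_G\otimes\F_p$. So $1+\lambda$ is the {\it only} element of dimension $1$ in $K_0(G)\otimes\F_p$ that is killed by $j$.

\begin{proof}
The proof has five steps. The first two construct $j$, the next two prove (b), and the last proves (c).

{\it Step 1}. Let $H_t$ be the Rees algebra of $H$, so that the right hand side of the defining relation is multiplied by $t^2$. Proposition \ref{Prop:center}(1) makes it a finite $Z[t]$-algebra. Put
$$\HH:=H_t\otimes_{Z[t]}A[[t]].$$
This algebra is $t$-torsion free and $t$-adically complete, and $\HH/t\HH=(S(V)\otimes_ZA)\#\Gamma$.

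We have $H_t/(t^2)=(S(V)\#\Gamma)[t]/(t^2)$, and its center lies in $S(V)[t]/(t^2)$. So $\HH/t^2\HH$ is the smash product of $\Gamma$ with a commutative algebra containing $V$. The idempotents of (\ref{eq:split}) lift uniquely to this commutative algebra.

Together with $\Gamma$, these idempotents span a copy of the separable algebra $\F^{\Gamma/G}\#\Gamma$. By separability, its embedding into $\HH/t^2\HH$ lifts to $\HH$. After conjugating by an element of $1+t^2\HH$, we may assume that the lift is the given embedding on $\F\Gamma$.

We thus get an idempotent $\epsilon\in\HH$ commuting with $G$. Its conjugates under $\Gamma/G$ are orthogonal with sum $1$, and
\begin{equation}\label{eq:eps}
[\epsilon,x]\in t^2\HH\quad\text{for all }x\in V.
\end{equation}
The algebra $\HH$ is a matrix algebra over $\B:=\epsilon\HH\epsilon$, and $\B/t\B=\hS\#G$. In particular, $\B$ has finite global dimension.

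{\it Step 2}. Put $\tA^\circ:=\K((t))[[u^p,v^p]]$ and $A^\circ:=(\tA^\circ)^G$. Then $A^\circ$ is the completion of $A[[t]]$ at the prime generated by $\m$. Let $H^\circ:=\HH\otimes_{A[[t]]}A^\circ$.

The map $z\mapsto t^{-\deg z}z$ on homogeneous elements of $\tZ$ extends to a $G$-equivariant map $\theta:\tA\to\tA^\circ$. It is an extension of the coefficient field followed by a rescaling of $u^p,v^p$. Since $H_t[t^{-1}]=H[t^{\pm1}]$, we have
$$H^\circ=H_A\otimes_{A,\theta}A^\circ.$$

The algebra $\DD\otimes_{\K,\theta}\K((t))$ is still a division algebra. Indeed, the Rees algebra of $\Weyl(V^G)$ gives a $\K[[t]]$-order in it whose reduction modulo $t$ is the field $\LL$. So base change along $\theta$ takes the modules $\Pro_\tau$, $\tau\in\operatorname{Irr}(G)$, to the indecomposable projectives over $H^\circ$, and the $L_\tau$ to the simples. It identifies $K_0(H^\circ)$ with $K_0(H_A)=K_0(G)$, and (\ref{eq:Euler}), (\ref{eq:rank}) remain valid over $A^\circ$.

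For a representation $\tau$ of $G$, define
$$j(\tau):=[H^\circ\epsilon\otimes_G\tau].$$
Property (a) holds because $\HH=\HH\epsilon\otimes_{\F G}\F\Gamma$ as an $\HH$-$\F\Gamma$-bimodule.

{\it Step 3}. We compute the dimension and the determinant of $j(\beta)$. Consider the $A[[t]]$-module $E_\tau:=e\HH\epsilon\otimes_G\tau$. It is $t$-torsion free, and
$$E_\tau/tE_\tau\cong(\hS\otimes\tau)^G\cong(\tA\otimes\rho\otimes\tau)^G,$$
where $\rho$ is a representation of $G$ of dimension $p^{2n}$. So $E_\tau$ is maximal Cohen--Macaulay of rank $p^{2n}\dim\tau$. By (\ref{eq:rank}), $\dim j(\tau)=p\dim\tau$.

The complement in $\Spec A[[t]]$ of the zero locus of $\m$ is regular, so $E_\tau$ is locally free on it. Since $\tA[[t]]$ is factorial, the Picard group of this complement is $\Hom(G,\F^\times)$. Restriction to the punctured spectra of $A=A[[t]]/(t)$ and of $A^\circ$ is the identity on this group. Therefore $c_1(E_\tau\otimes A^\circ)=\det(\rho\otimes\tau)$. For $\beta\in P_G$, formula (\ref{eq:rank}) now gives
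$$\det j(\beta)=(\det\beta)^{p^{2n}}=\det\beta.$$

{\it Step 4}. We show that $j^\top$ preserves $(\cdot,\cdot)$. Together with Step 3 and Lemma \ref{Lem:lattice}, this will prove (b).

Let $M$ be an $H^\circ$-module of finite length. Choose a finitely generated $\B$-submodule $M_t\subset\epsilon M$ with $M_t[t^{-1}]=\epsilon M$. It is free of finite rank over $\K[[t]]$. The quotient $\overline{M}:=M_t/tM_t$ is an $\hS\#G$-module of finite length. Let $[\overline{M}]\in K_0(G)$ be its class as a representation over $\LL$. For a representation $\tau$ of $G$ we have
$$d\langle j(\tau),[M]\rangle=\dim_{\K((t))}\Hom_G(\tau,\epsilon M)=\dim_\K\Hom_G(\tau,\overline{M})=d\langle\tau,[\overline{M}]\rangle.$$
Thus $[\overline{M}]=j^\top[M]$.

For a second such module $M'$, the complex $R\Hom_\B(M_t,M'_t)$ is perfect over $\K[[t]]$. Its generic fiber is $R\Hom_{H^\circ}(M,M')$, with Euler characteristic $d([M],[M'])$. Its special fiber is $R\Hom_{\hS\#G}(\overline{M},\overline{M}')$, with Euler characteristic $d([\overline{M}],[\overline{M}'])$ over $\K$. The two numbers are equal, as required.

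{\it Step 5}. Put $\nu:=1+\sum_{s\in G\setminus\{1\}}c(s)s$. By (\ref{eq:lambda}) and Step 4,
$$|G|\,\langle j(1+\lambda),[M]\rangle=\tr_\LL(\nu\mid\overline{M}).$$
So (c) will follow once we show that this trace vanishes for every $M$. The argument is modeled on \cite{Ga}.

For $x\in V$, put $\tilde{x}:=\epsilon x\epsilon$. By (\ref{eq:eps}), $\tilde{x}\tilde{y}\equiv\epsilon xy\epsilon$ modulo $t^4$. Also $\epsilon s\epsilon=0$ for $s\notin G$. So, for $x,y\in V^G$, the following relations hold in $\B$ modulo $t^4$:
$$[\tilde{x},\tilde{y}]=t^2\omega(x,y),\qquad [\tilde{x},\tilde{u}]=[\tilde{x},\tilde{v}]=0,\qquad [\tilde{u},\tilde{v}]=t^2\nu.$$

Let $\mathcal{K}$ be obtained from the Rees algebra of $\Weyl(V^G)$ by dividing by $t^3$ and inverting all elements that are nonzero modulo $t$. This is a local ring, flat over $\F[t]/(t^3)$, with $\mathcal{K}/t\mathcal{K}=\LL$ and $[\mathcal{K},\mathcal{K}]\subset t^2\mathcal{K}$. It acts on $M_t/t^3M_t$ through the elements $\tilde{x}$, and this action commutes with $\tilde{u},\tilde{v}$ and $G$. Since $M_t$ is $t$-torsion free, any lift of an $\LL$-basis of $\overline{M}$ is a $\mathcal{K}$-basis of $M_t/t^3M_t$.

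The operators $u,v$ on $\overline{M}$ are nilpotent and commute. Choose a basis in which both are strictly upper triangular, and lift it to a basis $(m_a)$. Write
$$\tilde{u}m_a=\sum_b\alpha_{ab}m_b,\qquad \tilde{v}m_a=\sum_b\beta_{ab}m_b,\qquad \alpha_{ab},\beta_{ab}\in\mathcal{K}.$$
The diagonal entries of $[\tilde{u},\tilde{v}]$ add up to $\sum_{a,b}[\beta_{ab},\alpha_{ba}]$. By triangularity, for each pair $(a,b)$ at least one of $\beta_{ab},\alpha_{ba}$ is divisible by $t$. So every term lies in $t^3\mathcal{K}=0$. On the other hand, the diagonal entries of $t^2\nu$ add up to $t^2\tr_\LL(\nu\mid\overline{M})$. Hence the trace is zero.
\end{proof}

\section{Proofs of the main results}\label{S_proofs}
\subsection{Necessity}
Assume that $H_c$ and $H'_{c'}$ are derived equivalent, and let $T,\Psi$ be as in Section \ref{SS_spread}. Shifting $T$ if necessary, we may assume $\dim\Psi(1)\geqslant0$.

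\begin{Prop}\label{Prop:K0}
There is an admissible $\sigma$ such that, when $\Gamma'$ is identified with $\Gamma$ via $\sigma$, each $K_0(G_i)$ has an automorphism $\Psi_i$ with the following properties.
\begin{itemize}
\item[(i)] $\Psi_i$ preserves $\dim$ and restricts to some $w_i\in W_{G_i}$ on $P_{G_i}$.
\item[(ii)] $\Psi_i(\beta|_{G_i})=\Psi(\beta)|_{G_i}$ for all $\beta\in K_0(\Gamma)$.
\item[(iii)] $\Psi_i(1+\lambda_i(c))=1+\lambda_i(c'\circ\sigma)$.
\end{itemize}
\end{Prop}
\begin{proof}
A collection $(\sigma,\Psi_1,\ldots,\Psi_r)$ satisfying (i) and (ii) is determined by $\sigma$ and the $w_i$. So there are finitely many such collections. By Lemma \ref{Lem:dense}, it is enough to find, for each reduction, one that satisfies (iii) modulo $p$.

Fix a reduction. The complex $T_\F$ of Lemma \ref{Lem:spread} induces an isomorphism between the centers of $H_\F$ and $H'_\F$. By Proposition \ref{Prop:center} and Lemma \ref{Lem:lift}, we get an admissible $\sigma$ and a $\sigma$-equivariant isomorphism $\tZ\cong\tZ'$. Let $G:=G_i$. This isomorphism matches the fixed loci of $G$ and $\sigma(G)$, so it identifies the two pairs $(\tA,G)$.

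Represent $T_\F$ by a bounded complex of finitely generated projective left $H'_\F$-modules and tensor it with $A$ over the center. Since $A$ is flat, we get a tilting complex over $H'_A$ whose opposite endomorphism algebra is $H_A$. The corresponding equivalence sends $H_A\otimes_\Gamma\tau$ to the base change of $T_\F\otimes_\Gamma\tau$.

Let $f$ be as in Lemma \ref{Lem:local_equiv}, and let $j,j'$ be the maps of Proposition \ref{Prop:key} for the two algebras. By Proposition \ref{Prop:key}(a),
$$fj(\beta|_G)=j'(\Psi(\beta)|_G),\qquad\beta\in K_0(\Gamma).$$
Define $\Psi_i:=j'^{-1}fj$ on $K_0(G)\otimes\Q$. It satisfies (ii). By Lemma \ref{Lem:local_equiv} and Proposition \ref{Prop:key}(b), one of $\pm\Psi_i$ satisfies (i). The sign is $+$ because $\Psi_i(1)=\Psi(1)|_G$ has nonnegative dimension. As $K_0(G)=\Z\cdot1\oplus P_G$, it follows that $\Psi_i$ is an automorphism of $K_0(G)$ itself.

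We can therefore reduce the equality $j'\Psi_i=fj$ modulo $p$. By Proposition \ref{Prop:key}(c), the element $\Psi_i(1+\lambda_i(c))$, which has dimension $1$, is killed by $j'$. The only such element is $1+\lambda_i(c'\circ\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Sufficiency was proved in Section \ref{SS_suff}. For necessity, take $\sigma$ and $\Psi_i$ from Proposition \ref{Prop:K0}, and put $\mu_i:=\Psi(1)|_{G_i}-1$. Then $(\mu_i)_i\in\Lambda$, and
$$\lambda_i(c'\circ\sigma)-\mu_i=w_i\lambda_i(c).$$
Both the left hand side and $\lambda_i(c)$ are $N_i$-invariant. By Lemma \ref{Lem:fold}, we can replace $w_i$ with an element of $W_{G_i}^{N_i}$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:iso}}
{\it Part} (1). The map that fixes $V$ and sends $\gamma\in\Gamma$ to $\chi(\gamma)\gamma$ is an isomorphism $H_c\to H_{\chi c}$. This gives sufficiency.

Conversely, apply Proposition \ref{Prop:K0} to the bimodule defined by an isomorphism. It sends the free module to the free module, so $\Psi$ preserves the regular representation. Hence $\Psi_i(\delta)=\delta$.

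Put $\chi:=\det\Psi(1)$, and let $g_i$ be $\Psi_i$ followed by multiplication by $\chi^{-1}$. By Lemma \ref{Lem:lattice}, $g_i$ acts on $P_{G_i}$ by an element of $W_{G_i}$. Also $g_i(1)-1$ has trivial determinant, so it lies in $Q_{G_i}$. Thus $g_i$ acts on $1+P_{G_i}\otimes\mathbb{R}$ as an element of the affine Weyl group $W_{G_i}\ltimes Q_{G_i}$.

It fixes $\delta/|G_i|$. This point pairs positively with all simple affine roots, so it lies in the open fundamental alcove. Hence $g_i$ is the identity. Now (iii) and (\ref{eq:lambda}) give $c'\circ\sigma=\chi^{-1}c$.

{\it Part} (2). Sufficiency is (Q1). Conversely, an isomorphism between the spherical subalgebras is defined over some $\R$, because these algebras are finitely generated. Fix a reduction. As before, we obtain an admissible $\sigma$ and, for each $G=G_i$, an $A$-linear isomorphism $eH_Ae\cong e'H'_Ae'$.

By Proposition \ref{Prop:center}(3), the functor $M\mapsto eM$ is an equivalence between the categories of $A$-reflexive modules over $H_A$ and over $eH_Ae$. By Lemma \ref{Lem:Morita}, the former are exactly the projective $H_A$-modules. So our isomorphism extends to an $A$-linear Morita equivalence that sends $H_Ae$ to $H'_Ae'$.

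For the corresponding map $f$ we have $fj(1)=j'(1)$. Hence $j'^{-1}fj$ fixes $1$ and acts on $P_G$ by some $w_i\in W_G$. As in the proof of Proposition \ref{Prop:K0}, we get $\lambda_i(c'\circ\sigma)\equiv w_i\lambda_i(c)$ modulo $p$. There are finitely many possibilities for $\sigma$ and the $w_i$, so Lemmas \ref{Lem:dense} and \ref{Lem:fold} finish the proof.

{\it Part} (3). By Theorem \ref{Thm:main}, it is enough to show that a derived equivalence forces a Morita equivalence when $H:=H_c$ is simple. Let $T$ be an invertible complex of $H$-$H'_{c'}$-bimodules, and let $M$ be a nonzero cohomology bimodule of $T$.

Since $M$ is finitely generated on the right and $H$ is simple, $H$ embeds into a finite sum of copies of $M$ as a left module. So $M$ is not torsion over the prime Noetherian ring $H$, and $\Hom_H(M,H)\neq0$. By simplicity, $M$ is a generator of $H\md$.

Let $a\leqslant b$ be the lowest and the highest degrees in which $T$ has cohomology. Since $H^b(T)$ is a generator, there is a nonzero map $H^b(T)\to H^a(T)$. It gives a morphism $T\to T[a-b]$ of complexes of left modules that is nonzero on $H^b$. As $T$ is tilting, $a=b$.

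So $T$ is a shift of a generator $M$ with no higher self-extensions. Then $\Ext^{>0}_H(M,H)=0$, and $M$ is projective because $H$ has finite global dimension. Thus $M$ defines a Morita equivalence. \qed

\subsection{Rational Cherednik algebras}
\begin{proof}[Proof of Corollary \ref{Cor:Chered}]
The Kleinian subgroups of $W$ are the cyclic stabilizers of the reflection hyperplanes. Each $N_i$ centralizes $G_i$, and the restriction map $\Hom(W,\C^\times)\to\prod_i\Hom(G_i,\C^\times)$ is bijective \cite[3.3.1]{Ro}. So $\Lambda=\bigoplus_iP_{G_i}$ and $\NW=\prod_i\mathfrak{S}_{|G_i|}$.

For $G_i$ of order $\ell$, define $a_0,\ldots,a_{\ell-1}$, up to a common summand, by
$$a_m-a_{m-1}=\langle\lambda_i(c),{\det}_\h^m\rangle,\qquad 1\leqslant m\leqslant\ell-1.$$
By the formulas in \cite[Section 2.4]{L1}, the Hecke parameters are the numbers $\exp(2\pi\sqrt{-1}a_m)$. The group $\mathfrak{S}_\ell$ permutes the $a_m$, and $P_{G_i}$ shifts them by arbitrary integers. In particular, $\Lambda$ is the lattice of integral shifts used in \cite{L1}. The equivalence of (1) and (2) is now a restatement of Theorem \ref{Thm:main}.

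We turn to categories $\OCat$. Shifts by $\Lambda$ are covered by \cite[Theorem 1.1]{L1}. For an element of $\NW$ we may then assume, as in Section \ref{SS_suff}, that both parameters satisfy (Q3). A finitely generated module $M$ lies in $\OCat$ if and only if the Euler element acts on it locally finitely, with the real parts of the eigenvalues bounded below. For such parameters, this condition can be tested on $eM$. The isomorphism of (Q1) preserves the Euler element up to a constant, since $S(V)^W$ has no elements of degree $1$. So the resulting Morita equivalence preserves $\OCat$.

Finally, let $\sigma$ be admissible. Since $\h$ is irreducible, $\sigma$ is induced by a symplectic map that either preserves $\h$ and $\h^*$ or exchanges them. In the first case, $\OCat_{c'}\cong\OCat_{c'\circ\sigma}$. In the second, $\OCat_{c'}$ is identified with the category $\OCat$ of $H_{c'\circ\sigma}$ for the opposite triangular decomposition. Taking restricted duals identifies this with the opposite of the category $\OCat$ of right $H_{c'\circ\sigma}$-modules. The latter is derived equivalent to $\OCat_{c'\circ\sigma}$ by \cite[Section 4.1]{GGOR}.
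\end{proof}

\subsection{The lattice cannot be enlarged}\label{SS_example}
Let $s_1,\ldots,s_5$ be pairwise anticommuting involutions of $\C^4$ with $s_1\cdots s_5=1$. They generate the subgroup $\Gamma\subset\operatorname{Sp}_4(\C)$ of order $32$ studied in \cite{BS}. Its symplectic reflections form the five conjugacy classes $\{\pm s_i\}$, and $G_i=\{1,s_i\}$.

In the coordinates $\langle\lambda_i(c),\operatorname{sgn}\rangle=(1-c(s_i))/2$, we have $\Par=\C^5$ and $\bigoplus_iP_{G_i}^{N_i}=\Z^5$. The group $\NW$ acts by sign changes, and the admissible automorphisms act by permutations.

Suppose that $\beta\in K_0(\Gamma)$ has dimension $0$ and gives $(m_1,\ldots,m_5)\in\Lambda$. Then $(\det\beta)(s_i)=(-1)^{m_i}$, so $\sum_im_i$ is even. Hence $\mu:=(1,0,0,0,0)$ does not lie in $\Lambda$.

Choose $c$ so that the coordinates of $\lambda(c)$, together with $1$, are linearly independent over $\Q$. Define $c'$ by $\lambda(c')=\lambda(c)+\mu$. If $\lambda(c')\in g\lambda(c)+\Lambda$ for a signed permutation $g$, then $g=1$ and $\mu\in\Lambda$, which is false. By Theorem \ref{Thm:main}, $H_c$ and $H_{c'}$ are not derived equivalent.

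So the conjecture of \cite[Section 7.1]{L1} fails for the lattice proposed there, which in this example is $\Z^5$. There is no conflict with \cite[Theorem 1.2]{L2}, which is stated for the image of $\Pic(X^{reg})$. In fact, for every $\Gamma$ this image equals $\Lambda$: one inclusion was checked in Section \ref{SS_suff}, and the other follows from (Q2) and Theorem \ref{Thm:main} at a very general parameter. The description of the image as a direct sum in \cite[Section 2.2]{L2} is thus valid for complex reflection groups, but not for all $\Gamma$.

\section{An open problem}\label{S_open}
When $H_c$ is not simple, Theorem \ref{Thm:main} gives a necessary condition for Morita equivalence, but we have not determined how a derived equivalence class splits into Morita classes. For example, let $W=\mathfrak{S}_m$, and let $k\in(0,1)$ be a rational number with denominator between $3$ and $m$. The Rational Cherednik algebras with parameters $k$ and $1-k$ are derived equivalent. Can they be Morita equivalent? Deciding this seems to require information from the strata of higher codimension.

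\end{document}
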